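\documentclass{amsart}
\usepackage{amssymb}
\title{Bijections of affine space over a differential field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cr}{Cr}

\begin{document}

\begin{abstract}
We prove the Ax--Grothendieck theorem for differential operators. Over a
differentially closed field $K$ of characteristic zero, with any number of
commuting derivations, an injective differential polynomial map
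$K^n\to K^n$ is surjective, and its inverse is a differential polynomial
map. The same holds on every smooth variety. When denominators are allowed,
we construct transformations of the plane which show that the differential
Cremona group is not generated by the de Jonqui\`eres transformations
together with those of any bounded order. This rules out a structure
theorem of Noether's kind, about which Ritt asked.
\end{abstract}

\maketitle

Two classical theorems describe the bijections of affine space over an
algebraically closed field. By the theorem of Ax \cite{A} and Grothendieck
\cite[10.4.11]{G}, found for affine space by Bia{\l}ynicki-Birula and
Rosenlicht \cite{BR}, an injective polynomial map of a variety to itself is
surjective. By the theorem of M.~Noether, the birational maps of the plane
are generated by those of degree at most two. Each raises a question when
polynomials are replaced by differential polynomials. The first is whether
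an injective differential polynomial map $K^n\to K^n$, with $K$
differentially closed, must be surjective. This is the basic instance for
such fields of the pigeonhole principle studied by Kraj\'{\i}\v{c}ek and
Scanlon \cite{KS}, and we know of no earlier answer for any $n\geq2$. The
usual reduction to finite fields is not available, since a finite field has
no nonzero derivation. The second question was put by Ritt in 1950
\cite[Appendix]{R}: do the differential Cremona transformations in two
variables obey a structure theorem like Noether's? We use the following
terms.

\begin{definition}
Let $k$ be a field of characteristic zero with one derivation, and let
$k\langle x_1,\dots,x_n\rangle$ be the field of differential rational
functions. The differential Cremona group $\Cr_n(k)$ is the group of its
differential automorphisms over $k$. An element $\sigma$ has order at most
$N$ if no derivative of order greater than $N$ occurs in any $\sigma x_i$
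or $\sigma^{-1}x_i$. It is a de Jonqui\`eres transformation if it fixes
$x_1,\dots,x_{n-1}$ and sends $x_n$ to $(ax_n+b)/(cx_n+d)$, where
$a,b,c,d\in k\langle x_1,\dots,x_{n-1}\rangle$ may have any order.
\end{definition}

\noindent Both questions involve shifts resembling those by which Cluckers and
Haskell \cite{CH} made the Grothendieck ring of a $\Z$-valued field vanish.
On the nonzero elements of the valuation ring, the maps $x\mapsto\pi x$ and
$(x,y)\mapsto(x,xy)$ are injective but shift the valuation, and the part
which they leave vacant has class zero. Spaces of infinite jets have room
for such shifts, as $y\mapsto ty$ on $\C[[t]]$ shows. We work with
the $\Z$-valuations of a differential function field. For the first
question, we prove that an injective operator cannot distort these
valuations. It therefore identifies the jet space with an open subset, and
the vacant part is empty because its virtual Poincar\'e polynomial is zero.
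For the second, the substitution $y'=Xx^{(q)}$, a differential form of
$(x,y)\mapsto(x,xy)$, moves infinitely many valuations one step up a
ladder, at a height where transformations of small order move nothing.

The first question is answered positively in Theorem~\ref{ax}, for partial
as well as ordinary differential operators and on all smooth varieties. The
second is answered negatively in Theorem~\ref{ritt}, over every $k$ and for
every $n\geq2$.

Ax's theorem was extended to algebraic difference operators by Gromov
\cite{Gr}, and a version for division rings is given in \cite{PS}. The use
of cohomology to exclude a proper open embedding goes back to Borel
\cite{Bo}. On Ritt's question the closest work is that of Ollivier
\cite{O}, who showed that the most direct analogue of Noether's theorem
fails; this corresponds to $N=0$ in Theorem~\ref{ritt}. It left open whether
one can repair the statement by adding generators of higher order, such as
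contact transformations. Theorem~\ref{ritt} resembles the theorem of Hudson
and Pan \cite{P} on ordinary Cremona groups in dimension at least three.
The device of a set of divisors which is preserved up to finitely many
exceptions is taken from birational geometry, see \cite{CC} and \cite{LS}.

Let $K$ be a differentially closed field of characteristic zero, with a
finite set $\Delta$ of commuting derivations. For a differential ring $R$,
write $R[\Delta]$ for the ring of linear differential operators over $R$.
If $E\supset K$ is a differential field, then $E[\Delta]$ is an Ore domain,
so its modules have a rank. The rule $\delta(da)=d(\delta a)$ makes
$\Omega_{E/K}$ such a module, and its rank is the differential
transcendence degree of $E$ over $K$ \cite{J}.

Let $Y$ be a smooth irreducible variety of dimension $n$ over $K$, let
$J_r$ be its prolongation space of order $r$, and put $J=\varprojlim J_r$
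(see \cite{Bu} and \cite{MS}). Over an affine open set $Y_0$ with \'etale
coordinates $y_1,\dots,y_n$, the scheme $J$ is the spectrum of the
polynomial ring over $\Oc(Y_0)$ in the proper derivatives of the $y_i$, and
$J_r$ uses the derivatives of order at most $r$. On this chart
$\Omega_{J/K}$ is free over $\Oc_J[\Delta]$ with basis $dy_1,\dots,dy_n$.
The projections $J_{r+1}\to J_r$ are locally trivial bundles of affine
spaces, and $J$ is integral, separated and quasi-compact. Every
$K$-morphism from a differential $K$-scheme to $Y$ lifts uniquely to a
differential morphism to $J$. We write $F$ for the function field of $J$.

\begin{definition}
A differential operator on $Y$ is a $K$-morphism $f:J_r\to Y$. For each
differential field $L\supset K$ it defines a map $Y(L)\to Y(L)$, by
evaluation on the $r$-jet of a point, and it lifts to a differential
morphism $\tilde f:J\to J$.
\end{definition}

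For $Y=\A^n$ this is just an $n$-tuple of differential polynomials. Call a
point of $J$ \emph{differential} if the maximal ideal of its local ring is
stable under $\Delta$. A differential point is a \emph{hypersurface point}
if its residue field has differential transcendence degree $n-1$ over $K$.
Call a point \emph{divisorial} if it is the generic point of the preimage
of a prime divisor of some $J_r$.

\begin{proposition}\label{local}
Let $\xi\in J$ have local ring $\Oc$, maximal ideal $\m$ and residue field
$E$.
\begin{enumerate}
\item[(i)] The graded ring $\gr\Oc$ is $\Sym_E(\m/\m^2)$, and there is an
exact sequence
\[
0\to\m/\m^2\to E\otimes_{\Oc}\Omega_{\Oc/K}\to\Omega_{E/K}\to0.
\]
\item[(ii)] For each $b\in\Oc$ we have $\bigcap_j(b\Oc+\m^j)=b\Oc$.
\item[(iii)] $\Oc$ is the intersection of the local rings of the divisorial
points which specialize to $\xi$.
\item[(iv)] Every divisorial point specializes to a hypersurface point.
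\end{enumerate}
\end{proposition}

\begin{proof}
Let $(\Oc_r,\m_r)$ be the local ring of $J_r$ at the image of $\xi$. These
rings are regular, and $\Oc$ is their union.

(i) Both statements hold for each $\Oc_r$, the second because the
characteristic is zero, and they pass to the direct limit.

(ii) Suppose that $a,b\in\Oc_r$ and $a\in b\Oc_s+\m_s^j$, with $s\geq r$.
The map $\Oc_r\to\Oc_s$ is flat and its closed fibre is regular. Let $S$ be
the quotient of $\Oc_s$ by lifts of a regular system of parameters of this
fibre. Then $S$ is faithfully flat over $\Oc_r$ \cite[Corollary to
22.5]{Ma}, and its maximal ideal is $\m_rS$. Hence
\[
a\in(b\Oc_r+\m_r^j)S\cap\Oc_r=b\Oc_r+\m_r^j.
\]
If this holds for all $j$, then $a\in b\Oc_r$ by Krull's intersection
theorem.

(iii) An element of $F\setminus\Oc$ is a rational function on some $J_r$
which is not in $\Oc_r$. It therefore has a pole along a prime divisor
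through the image of $\xi$.

(iv) Let $T\subset J$ be the closure of the divisorial point. If $T$ does
not dominate $Y$, it is the preimage of a prime divisor $Y_1\subset Y$. We
then take the generic point of the jet scheme of the smooth locus of $Y_1$.

If $T$ dominates $Y$, we may shrink $Y$ until it is finite and \'etale over
an open set $V\subset\A^n$. Then $J$ is finite and \'etale over the jet
scheme of $V$. The image of $T$ is the zero scheme of an irreducible
differential polynomial $g$ of positive order. The general component of $g$
is a prime differential ideal which contains $g$, has differential
dimension $n-1$, and contains no nonzero polynomial of lower order than $g$
\cite[Chapter IV, \S\S6--7]{K}. It thus defines a differential point over
$V$, lying in the image of $T$. Since the covering is \'etale, any point of
$T$ above it is a hypersurface point.
\end{proof}

By (i), and (ii) with $b=0$, the $\m$-adic order extends to a valuation
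$v_\xi:F^\times\to\Z$. It is surjective unless $\xi$ is the generic point.

\begin{proposition}\label{rigid}
Let $f$ be a differential operator which is injective on $Y(K)$. For
$\xi\in J$ put $\xi'=\tilde f(\xi)$, and let
$(\Oc',\m',E')\to(\Oc,\m,E)$ be the induced map of local rings.
\begin{enumerate}
\item[(i)] If $\xi$ is differential, then $E'=E$. The morphism $\tilde f$
induces an automorphism of $F$, so for every $\xi$ we may regard $\Oc'$ as
a subring of $\Oc$ with the same field of fractions.
\item[(ii)] If $E\otimes_{E'}\m'/\m'^2\to\m/\m^2$ is bijective, then
$\Oc'=\Oc$.
\item[(iii)] If $\xi$ is a hypersurface point, then $\Oc'=\Oc$.
\item[(iv)] For every $\xi$ we have $\Oc'=\Oc$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We have $E=K\langle a\rangle$ and $E'=K\langle f(a)\rangle$ for a point
$a\in Y(E)$. The theory of $K$ eliminates quantifiers, and in it the
definable closure of a set is the differential field which it generates
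\cite{Mc}. So $f$ stays injective over a differentially closed field
containing $E$. Hence $a$ is definable over $E'$, which gives $E'=E$. If
$\xi$ is the generic point, then $E'$ has differential transcendence degree
$n$. The \'etale coordinates at $\xi'$ are then differentially independent,
so $\xi'$ is the generic point too.

(ii) By Proposition~\ref{local}(i) we have
$\gr\Oc=E\otimes_{E'}\gr\Oc'$. Let $a/b$ be a nonzero element of $\Oc$,
with $a,b\in\Oc'$. The initial form of $b$ divides that of $a$ in $\gr\Oc$.
Applying an $E'$-linear projection $E\to E'$, we see that it does so in
$\gr\Oc'$. So there is $c\in\Oc'$ such that $a-cb$ has higher $\m'$-adic
order than $a$. Since $a-cb$ still lies in $b\Oc$, we can repeat the step.
Thus $a\in b\Oc'+\m'^j$ for all $j$, and $a/b\in\Oc'$ by
Proposition~\ref{local}(ii).

(iii) By (i), $\xi'$ is a hypersurface point and $E'=E$. Put $M=\m/\m^2$
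and $M'=\m'/\m'^2$. Proposition~\ref{local}(i) embeds each of them in
$E[\Delta]^n$ as a submodule with quotient $\Omega_{E/K}$, of rank $n-1$.
So both have rank one.

Let $e\geq1$ be the least value of $v_\xi$ on $\m'\setminus\{0\}$. The
inclusions $\m'^j\subset\m^{ej}$ induce a homomorphism of differential
$E$-algebras
\[
\varphi:\gr\Oc'=\Sym_EM'\longrightarrow\gr\Oc=\Sym_EM,
\]
which multiplies degrees by $e$ and is nonzero on $M'$. We claim that
$\varphi$ is injective. Let $G$ be the field of fractions of $\Sym_EM$, and
consider the $G[\Delta]$-linear map
\[
G\otimes_EM'\to\Omega_{G/E}=G\otimes_EM:\quad
c\otimes b\mapsto c\,d\varphi(b).
\]
It is nonzero, because a nonzero form of positive degree has nonzero
differential in characteristic zero. Its source and target are submodules
of $G[\Delta]^n$, so they are torsion-free, and they have rank one. The map
is therefore injective. So $\varphi$ sends an $E$-basis of $M'$ to elements
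with linearly independent differentials. These elements are algebraically
independent over $E$, which proves the claim.

It follows that $v_\xi(a)=e\,v_{\xi'}(a)$ for all nonzero $a\in\Oc'$. Since
$\Oc'$ has field of fractions $F$ and $v_\xi(F^\times)=\Z$, we get $e=1$.
Thus $\varphi$ comes from an inclusion $M'\subset M$. Each element of
$\m\setminus\m^2$ is a quotient of two elements of $\Oc'$, so its initial
form lies in the field of fractions of $\Sym_EM'$. But an element of
$M\setminus M'$ is transcendental over that field. Hence $M'=M$, and (ii)
applies.

(iv) The equality $\Oc'=\Oc$ is preserved by localization. By (iii) and
Proposition~\ref{local}(iv), it therefore holds at every divisorial point.

Now let $\xi$ be arbitrary. Choose \'etale coordinates $y_i$ on $Y$ at the
image of $\xi$, and $z_j$ at the image of $\xi'$. Regard the $z_j$ as
elements of $\Oc'\subset\Oc$. By (i), the $dz_j$ form a basis of
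$\Omega_{F/K}$ over $F[\Delta]$, so we can write
\[
dy_i=\sum_jP_{ij}\,dz_j,\qquad P_{ij}\in F[\Delta].
\]
Let $\eta$ be a divisorial point which specializes to $\xi$. Since
$\Oc_{\tilde f(\eta)}=\Oc_\eta$, the $dz_j$ form a basis of
$\Omega_{\Oc_\eta/K}$ over $\Oc_\eta[\Delta]$, so the coefficients of the
$P_{ij}$ lie in $\Oc_\eta$. By Proposition~\ref{local}(iii) they lie in
$\Oc$. Consequently $\Oc\otimes_{\Oc'}\Omega_{\Oc'/K}\to\Omega_{\Oc/K}$ is
bijective.

Compare the sequence of Proposition~\ref{local}(i) at $\xi'$, tensored with
$E$, with the sequence at $\xi$. The middle map is bijective. The map
$E\otimes_{E'}\Omega_{E'/K}\to\Omega_{E/K}$ is injective in characteristic
zero. By the snake lemma the hypothesis of (ii) holds.
\end{proof}

\begin{theorem}\label{ax}
Let $Y$ be a smooth irreducible variety over a differentially closed field
$K$ of characteristic zero.A differential operator on $Y$ which is injective on $Y(K)$ is bijective,
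and its inverse is a differential operator.
\end{theorem}

\begin{proof}
Let $f$ be the operator. The inverse of the automorphism of $F$ in
Proposition~\ref{rigid}(i) defines a rational map $g$ from $J$ to $Y$. By
Proposition~\ref{rigid}(iv), for each $\xi$ the map $g$ extends to
$\Spec\Oc_{\tilde f(\xi)}$. As $Y$ is of finite type, $g$ extends to a
neighbourhood of $\tilde f(\xi)$, which we may take to come from some
$J_s$. The preimages under $\tilde f$ of finitely many such neighbourhoods
cover $J$. So $g$ is defined on an open set $U\supset\tilde f(J)$ which is
the preimage of an open set $U_s\subset J_s$. Lift $g$ to a differential
morphism $\tilde g:U\to J$. The morphisms $\tilde f:J\to U$ and $\tilde g$
are mutually inverse at the generic point, and hence everywhere, since $J$
is integral and separated. It remains to prove that $U_s=J_s$.

For $s'\geq s$, let $U_{s'}\subset J_{s'}$ be the preimage of $U_s$. A
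morphism from $J$ or $U$ to a variety factors through a finite level.
Applying this to $\tilde f$, then $\tilde g$, then $\tilde f$ again, we
obtain in turn morphisms $\alpha,\beta,\gamma$,
\[
J_{r'}\xrightarrow{\ \gamma\ }U_{s'}\xrightarrow{\ \beta\ }J_r
\xrightarrow{\ \alpha\ }U_s,
\]
such that $\alpha\beta$ and $\beta\gamma$ are the projections. The
derivations play no further role. These finitely many varieties and
morphisms, together with the bundle structures, are defined over a
countable algebraically closed field, so we may assume that they are
complex. The projections are then homotopy equivalences. Hence $\beta$
induces an isomorphism on rational cohomology, and this is an isomorphism
of mixed Hodge structures.

For a complex variety $V$, consider the virtual Poincar\'e polynomial
\[
P(V)=\sum_{i,j}(-1)^i\dim\gr^W_jH^i_c(V,\Q)\,T^j.
\]
It factors through the Grothendieck ring of varieties, and it has degree
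$2\dim V$ if $V$ is nonempty \cite[\S4.5]{F}. If $V$ is smooth and
connected, Poincar\'e duality shows that $T^{-2\dim V}P(V)$ depends only on
the mixed Hodge structures $H^i(V,\Q)$. So this quantity is the same for
$U_s$, $U_{s'}$, $J_r$ and $J_s$. As $\dim U_s=\dim J_s$, we obtain
\[
P(J_s\setminus U_s)=P(J_s)-P(U_s)=0.
\]
Thus $U=J$, and $g$ is a differential operator inverse to $f$.
\end{proof}

Here are two special cases of Theorem~\ref{ax}, and two examples which
limit the second of them.
\begin{itemize}
\item If $f_1,\dots,f_n\in K\{y_1,\dots,y_n\}$ define an injective map
$K^n\to K^n$, then $y_i\mapsto f_i$ is an automorphism of the ring of
differential polynomials.

\item Let $f$ be an $n$-tuple of partial differential polynomials with
constant complex coefficients, and suppose that $f$ is injective on
$\C[[t_1,\dots,t_m]]^n$. Then $f$ is bijective there, with an inverse of
the same kind. To see this, take $K\supset\C$, and suppose that $f(a)=f(b)$
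in $K^n$ with $a_i\neq b_i$. The algebra $\C\{a,b,(a_i-b_i)^{-1}\}$ has
countable dimension, so it has a $\C$-algebra homomorphism to $\C$.
Taylor's formula lifts this to a differential homomorphism to
$\C[[t_1,\dots,t_m]]$, which contradicts injectivity. Theorem~\ref{ax} now
gives $K\{f\}=K\{y\}$, and hence $\C\{f\}=\C\{y\}$.

\item The two maps of \cite{CH} show that the preceding statement allows
neither variable coefficients nor differential constraints. The map
$y\mapsto ty$ is injective on $\C[[t]]$ and omits $1$. The map
$(x,y)\mapsto(x,xy)$ is injective on $\{(x,y)\in\C[[t]]^2\mid x'=1\}$ and
omits $(t,1)$.
\end{itemize}

We turn to Ritt's question. From here on there is one derivation, $k$ is
any differential field of characteristic zero, $n\geq2$,
$A=k\{x_1,\dots,x_n\}$, and $F$ is the field of fractions of $A$.

We need the following facts on general solutions \cite[Chapter II]{R}. Let
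$g\in A$ be irreducible. If $x_i$ occurs in $g$ with order $r$, then
$\partial g/\partial x_i^{(r)}$ is called a separant of $g$. There is a
prime differential ideal $\p_g$ which contains $g$ and none of its
separants. It is contained in every prime differential ideal which contains
$g$ and omits some separant. An element of $\p_g$ of order at most $r$ in
$x_i$ is a multiple of $g$. In the field of fractions $E_g$ of $A/\p_g$,
the $x_j$ with $j\neq i$ are differentially independent, and $E_g$ has
transcendence degree $r$ over the differential field which they generate.

Let $\rho(g)$ be the transcendence degree over $k$ of the subfield of
$E_g$ formed by the elements differentially algebraic over $k$. The $x_j$
with $j\neq i$ remain differentially independent over this subfield, so
$\rho(g)\leq r$. Write $v_g$ for the $g$-adic valuation of $F$. The ladder
mentioned at the beginning is the chain of sets
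\[
\Sc_q=\{v_g\mid g\in A\text{ irreducible},\ \rho(g)\geq q\},\qquad q\geq1.
\]

The group $\Cr_n(k)$ acts on the valuations of $F$. Given
$\sigma\in\Cr_n(k)$, put $X_i=\sigma x_i$ and $A^*=k\{X_1,\dots,X_n\}$.
Then $\sigma\Sc_q$ is the set defined like $\Sc_q$, with $A^*$ in place of
$A$. The $\sigma$ for which $\sigma\Sc_q$ and $\Sc_q$ have finite symmetric
difference form a subgroup, which we call $\Gamma_q$.

Suppose that $A[1/h]=A^*[1/h^*]=R$, for nonzero $h\in A$ and $h^*\in A^*$.
Up to scalars, the irreducible $g\in A$ not dividing $h$ correspond
bijectively to the irreducible $g^*\in A^*$ not dividing $h^*$, by the rule
$gR=g^*R$. We then have $v_g=v_{g^*}$. For $g^*$, the separants, the field
$E_{g^*}$ and the number $\rho(g^*)$ are always formed in the coordinates
$X$.

\begin{lemma}\label{general}
In this situation, let $x_i$ occur in $g$ with order $r$. If $h$ and some
separant $S^*$ of $g^*$ have order at most $r$ in $x_i$, then
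$\rho(g)=\rho(g^*)$.
\end{lemma}

\begin{proof}
Choose $e$ with $h^eS^*\in A$. Since $g^*$ does not divide its own
separant, $g$ divides neither $h$ nor $h^eS^*$. By the assumption on
orders, neither lies in $\p_g$. So $\p_gR\cap A^*$ is a prime differential
ideal which contains $g^*$ and omits $S^*$, and therefore
$\p_{g^*}R\subset\p_gR$. Now $\p_{g^*}R\cap A$ is a prime differential
ideal which contains $g$ and omits its separants, so it contains $\p_g$.
Thus $\p_gR=\p_{g^*}R$ and $E_g\cong E_{g^*}$.
\end{proof}

\begin{proposition}\label{tame}
The group $\Gamma_q$ contains
\begin{enumerate}
\item[(i)] every de Jonqui\`eres transformation;
\item[(ii)] every transformation of order at most $N$, if $q>4N$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Write $X_n=(ax_n+b)/(cx_n+d)$ with $a,b,c,d$ in
$A_0=k\{x_1,\dots,x_{n-1}\}$. We can take
\[
h=(ad-bc)(cx_n+d),\qquad h^*=(ad-bc)(a-cX_n).
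\]
These have finitely many irreducible factors, so it suffices to prove that
$\rho(g)=\rho(g^*)$ whenever $g$ does not divide $h$. If $g$ or $g^*$ lies
in $A_0$, we may take $g^*=g=\sigma g$, and the equality is clear.
Otherwise let $r\geq0$ be the order of $g$ in $x_n$. An element of $F$ has
the same order in $x_n$ as in $X_n$, and no proper derivative of $x_n$
occurs in a unit of $R$. So $h$, $g^*$ and the separant of $g^*$ with
respect to $X_n$ all have order at most $r$ in $x_n$, and
Lemma~\ref{general} applies.

(ii) Passing from either system of coordinates to the other raises the
order of an element by at most $N$. Let $b\in A$ be a common denominator of
the $X_i$, and $b^*\in A^*$ one of the $x_i$, each of order at most $N$ in
its own coordinates. Let $h$ be the product of $b$ with a numerator of
$b^*$ in $A[1/b]$, and define $h^*$ symmetrically. Then
$A[1/h]=A^*[1/h^*]=R$, and $h,h^*$ have order at most $2N$ in their own
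coordinates. So every unit of $R$ has order at most $2N$ in both systems.

Let $g\in A$ be irreducible with $\rho(g)\geq q$, and let $r$ be its order.
Then $r>4N$, so $g$ does not divide $h$. Write $g=ug^*$ with
$u\in R^\times$, and let $s$ be the order of $g$ in the coordinates $X$. We
have $s\geq r-N>2N$. Hence $g^*$ also has order $s$, and for some $j$ it has
a separant $S^*$ with
\[
uS^*=\frac{\partial g}{\partial X_j^{(s)}}
=\sum_i\sum_{l\leq r}\frac{\partial g}{\partial x_i^{(l)}}\,
\frac{\partial x_i^{(l)}}{\partial X_j^{(s)}}.
\]
Differentiating $dx_i\in\Omega_{F/k}$ a total of $l$ times gives
\[
\frac{\partial x_i^{(l)}}{\partial X_j^{(s)}}
=\sum_{\substack{0\leq e\leq N\\ s-e\leq l}}\binom{l}{s-e}
\left(\frac{\partial x_i}{\partial X_j^{(e)}}\right)^{(l-s+e)}.
\]
Here $l-s+e\leq2N$. So the last expression has order at most $3N$ in the
coordinates $X$, and at most $4N<r$ in the coordinates $x$. It follows that
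$S^*$ has order at most $r$ in the coordinates $x$. Lemma~\ref{general},
applied to a variable of order $r$ in $g$, gives $\rho(g^*)=\rho(g)$. Thus
$\Sc_q\subset\sigma\Sc_q$, and by symmetry the two sets are equal.
\end{proof}

We can now write down the transformations which answer Ritt's question.
Abbreviate $x_1,x_2$ to $x,y$, and for $q\geq1$ put
\begin{equation}\label{tau}
X=\frac{y'}{x^{(q)}},\qquad
Z=y-\sum_{i=0}^{q-1}(-1)^iX^{(i)}x^{(q-1-i)}.
\end{equation}
For $q=1$ this is the Legendre transformation.

\begin{theorem}\label{ritt}
There is an element $\tau_q\in\Cr_n(k)$ which sends $x,y$ to $X,Z$ and
fixes $x_3,\dots,x_n$. If $q>4N$, then $\tau_q$ is not a product of de
Jonqui\`eres transformations and transformations of order at most $N$. In
particular, for $n\geq2$ there is no $N$ for which these transformations
generate $\Cr_n(k)$.
\end{theorem}

\begin{proof}
When we differentiate the second formula of \eqref{tau}, the sum
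telescopes and gives
\begin{equation}\label{parts}
Z'=y'-Xx^{(q)}+(-1)^qX^{(q)}x.
\end{equation}
Since $y'=Xx^{(q)}$ and $X^{(q)}\neq0$, we recover the old coordinates as
\begin{equation}\label{inverse}
x=(-1)^q\frac{Z'}{X^{(q)}},\qquad
y=Z+\sum_{i=0}^{q-1}(-1)^iX^{(i)}x^{(q-1-i)}.
\end{equation}
So $X,Z,x_3,\dots,x_n$ generate $F$, and $\tau_q$ exists. By
Proposition~\ref{tame} it suffices to prove that $\tau_q\notin\Gamma_q$.

Let $A^*=k\{X,Z,x_3,\dots,x_n\}$. Inverting $x^{(q)}$ and $X^{(q)}$ over
either $A$ or $A^*$ gives the same ring $R$. It has the form
$A[1/h]=A^*[1/h^*]$, with $h=(x^{(q)})^{q+2}X^{(q)}\in A$. For $c\in\Q$
consider
\[
g=x^{(q-1)}-c.
\]
Since $x^{(q-1)}$ does not occur in $h$, the polynomial $g$ does not divide
$h$. Since $\rho(g)\leq q-1$, we have $v_g\notin\Sc_q$.

By \eqref{inverse}, the element $(X^{(q)})^qg$ lies in $A^*$ and has order
$q$ in $Z$. It is linear in $Z^{(q)}$, with coefficient
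$\pm(X^{(q)})^{q-1}$. Removing a power of $X^{(q)}$ therefore leaves an
irreducible polynomial of order $q$ in $Z$, and this is $g^*$. So
$E_{g^*}$ has transcendence degree $q$ over
$L=k\langle X,x_3,\dots,x_n\rangle$, and $X^{(q)}\neq0$ in $E_{g^*}$.

The formulas \eqref{inverse} thus define elements $\bar x,\bar y$ of
$E_{g^*}$. They satisfy $\bar x^{(q-1)}=c$, and then \eqref{parts} gives
$\bar y'=X\bar x^{(q)}=0$. Hence the $q$ elements
\[
\bar x^{(i)}\quad(0\leq i\leq q-2),\qquad\bar y
\]
are differentially algebraic over $k$. The field which they generate over
$L$ is closed under the derivation and contains $Z$, so it is $E_{g^*}$.
They are therefore algebraically independent, and $\rho(g^*)\geq q$.

So $v_g=v_{g^*}$ belongs to $\tau_q\Sc_q\setminus\Sc_q$. Distinct $c$ give
distinct valuations, and hence $\tau_q\notin\Gamma_q$.
\end{proof}

\begin{remark}
\leavevmode
\begin{itemize}
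\item The bound $q>4N$ does not depend on $n$. So the plane transformation
$\tau_q$ still has no such factorization when auxiliary variables are
adjoined. Birational contact transformations of the plane have order at
most one, so $\tau_5$ is not a product of contact and de Jonqui\`eres
transformations.

\item Theorem~\ref{ax} does not cover singular varieties, general
differential varieties, or maps defined by cases. In particular, it does
not decide whether the Grothendieck ring of a differentially closed field
is nontrivial. One obstacle is Proposition~\ref{local}(iv), which fails
under differential constraints: on the variety $x'=1$, the divisor $x=0$
contains no differential point.
\end{itemize}
\end{remark}

\end{document}
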